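\documentclass[12pt]{article}
\usepackage{latexsym,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tV}{\tilde V}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\bf SPECTRAL AVERAGING TO ALL ORDERS\\
AND THE SMOOTHNESS OF THE DENSITY OF STATES\\
FOR RANDOM MAGNETIC SCHR\"ODINGER OPERATORS\\
AND RANDOM TOEPLITZ MATRICES}

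\bigskip
{\bf Abstract}
\end{center}

\noindent
Consider a Schr\"odinger operator on $L^2(\R^d)$, $d\geq1$, with periodic electric potential and magnetic field, perturbed by an Anderson-type potential whose coupling constants have a smooth density that is positive exactly on a bounded interval. We show that its integrated density of states is $C^\infty$ on the whole real line. The single-site potential is nonnegative and may have arbitrarily small support. Neither localization nor large disorder is assumed. In particular, the density of states of a random Landau Hamiltonian is smooth across the Landau levels and the mobility edges. By the same method, we show that the limiting eigenvalue distribution of random symmetric Toeplitz matrices has a $C^\infty$ density, which answers a question of Bryc, Dembo, and Jiang. Both results come from a form of spectral averaging that acts on infinitely many random variables at once.

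\section{Introduction and Main Results}\label{intro}

Combes, Hislop, and Klopp \cite{CHK} proved that the density of states (DOS) of a continuum Anderson model, or of a random Landau Hamiltonian, is locally bounded if the random variables have a bounded density. Here we carry spectral averaging to all orders of differentiation and use it to answer two questions. The first is whether the DOS of these operators is smooth at every energy when the probability density is smooth. The second is whether the limiting eigenvalue distribution of random Toeplitz matrices has a smooth density.

We begin with the operators $H_\omega=H_0+V_\omega$ on $L^2(\R^d)$, where
\[
H_0=(-i\nabla-A_0)^2+V_0,\qquad V_\omega=\sum_{j\in\Z^d}\omega_ju_j,\qquad u_j(x)=u(x-j).
\]
We put $\tV=\sum_ju_j$. The open cube of side $l$ centered at $x$ is $\Lambda_l(x)$, and $\Lambda_l=\Lambda_l(0)$. We write $\chi_\Lambda$ for the indicator function of $\Lambda$ and $\|\cdot\|_\Lambda$ for the norm of $L^2(\Lambda)$. Inner products are linear in the second argument. Our hypotheses are the following.

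\begin{description}
\item[(H1).] The potentials $A_0\in C^1(\R^d;\R^d)$ and $V_0\in L^\infty(\R^d)$ are real. Both $V_0$ and the magnetic field $dA_0$ are $\Z^d$-periodic.
\item[(H2).] The function $u\geq0$ is bounded, has compact support, and is positive on some nonempty open set. It is normalized so that $\tV\leq1$.
\item[(H3).] The $\omega_j$ are independent and have a common density $\rho\in C^\infty(\R)$. The set $\{\rho>0\}$ is a bounded interval $\cO=(a,b)$.
\end{description}

The normalization in (H2) is a matter of scaling, and the length of $\cO$ is arbitrary. By (H1), each lattice translation, followed by a gauge transformation, commutes with $H_0$. We call these operators magnetic translations. The integrated density of states (IDS) is
\[
N(E)=\E\{\Tr\chi_{\Lambda_1}\chi_{(-\infty,E]}(H_\omega)\chi_{\Lambda_1}\}.
\]
It agrees with the limit of the normalized eigenvalue counting functions \cite{DIM}.

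\begin{theorem}\label{main}
Under (H1)--(H3), in any dimension $d\geq1$, we have $N\in C^\infty(\R)$.
\end{theorem}

Hypothesis (H1) allows a constant magnetic field with any flux. We single out the two-dimensional case.

\begin{corollary}\label{landau}
Let $d=2$, $V_0=0$, and $A_0=\frac B2(-x_2,x_1)$ with $B\neq0$. Under (H2) and (H3), the DOS of the random Landau Hamiltonian is $C^\infty$ on $\R$.
\end{corollary}

When the disorder is weak enough for the Landau bands to be disjoint, each band contains an energy at which dynamical localization fails \cite{GKS}. Corollary \ref{landau} shows that no derivative of the DOS is singular at this transition.

We turn to the second question. Let $y_0,y_1,\ldots$ be independent, identically distributed, real random variables of variance one, and let $T_n=(y_{|i-j|})_{1\leq i,j\leq n}$. The empirical eigenvalue distribution of $T_n/\sqrt n$ converges almost surely to a probability measure $\gamma_T$ that does not depend on the law of $y_0$ \cite{BDJ,HM}. No closed formula for $\gamma_T$ is known. Bryc, Dembo, and Jiang \cite{BDJ} raised the question whether it has a smooth density, as their simulations suggested. Sen and Vir\'ag \cite{SV1} used spectral averaging to prove that it has a bounded density.

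\begin{theorem}\label{toeplitz}
The measure $\gamma_T$ has a density in $C^\infty(\R)$.
\end{theorem}

Theorem \ref{main} is a consequence of the following spectral averaging estimate. It holds in operator norm, in infinite volume, and without spatial cutoffs.

\begin{theorem}\label{average}
Assume (H1)--(H3). For every compact interval $I$ and every $k\geq0$,
\[
\sup_{\Re z\in I,\ 0<\Im z\leq1}\big\|\partial_z^k\,\E\{(H_\omega-z)^{-1}\}\big\|<\infty .
\]
\end{theorem}

Smoothness of the DOS has long been studied for lattice models (see, e.g., \cite{CFS,ST,BCKP}), which we do not consider here. In the continuum, the closest earlier result is due to Dolai, Krishna, and Mallick \cite{DKM}. They prove that the DOS is almost as smooth as $\rho$ in the region of exponential localization, under the complete covering condition $\tV=1$, and they leave open whether this condition can be relaxed. For smooth $\rho$, Theorem \ref{main} removes both restrictions. For Landau Hamiltonians, Wang \cite{Wang} obtained smoothness away from the Landau levels for strong fields, under further conditions. Explicit formulas are available for the Cauchy distribution \cite{KK}. For bounded couplings, we know of no earlier proof that the DOS of a Landau Hamiltonian is even continuous at a mobility edge. Our argument does not cover nonsmooth densities, such as the uniform one, or the Hankel matrices also considered in \cite{BDJ}. Its constants are not effective.

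The proof has points in common with \cite{CHK}. There, spectral averaging is reduced to a scalar computation by a self-adjoint dilation, unique continuation replaces the covering condition, and traces are reduced to matrix elements between nonrandom vectors. We use the second idea, and the other two have analogues here. We regard the averaged resolvent as the compression, to a vacuum vector, of the resolvent of a single operator on a larger space. By unique continuation, moving all the $\omega_j$ into the lower half-plane would make that operator invertible at real energies. The obstacle is that a shift of infinitely many variables turns the probability measure into a mutually singular one. The new step is to correct the generator of the shift, on large blocks of variables, by finite-rank operators. The corrected generator annihilates the vacuum, and almost none of the positivity is lost.

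Several other tools are borrowed. The deformation in Lemma \ref{deform} is the commutator method of Mourre \cite{Mo} and Jensen, Mourre, and Perry \cite{JMP}. Commutator methods on the probability space of a random operator were used by Duerinckx and Shirley \cite{DS}. Lemma \ref{loewner} is a version of L\"owner's theorem \cite{Lo}. Its proof by extension of an isometry, and the identity (\ref{model}), are familiar from the work of Agler, McCarthy, and Young \cite{AMY}. The operator model for $\gamma_T$ is taken from Sen and Vir\'ag \cite{SV1,SV2}.

Section \ref{mainproof} derives Theorems \ref{average} and \ref{main} from the existence of the corrected generator, which is established in section \ref{spave}. Section \ref{sectoep} treats Toeplitz matrices. The unique continuation and trace estimates are in the appendix, section \ref{appendix}.

\section{Proof of Theorem \ref{main}}\label{mainproof}

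We first describe the dilation, in a form that also serves in section \ref{sectoep}. Let $\cH=L^2(\R^d)$. (In section \ref{sectoep}, $\cH=\ell^2(\Z)$ and $u_j$ is the indicator of the site $j$.) Fix $k\geq0$. Choose $h\in L^2(\R)$ such that $|h|^2$ is the single-site density, and a self-adjoint operator $D$ on $L^2(\R)$ with $h$ in its domain. Let
\[
\cF=\bigotimes_{j\in\Z^d}L^2(\R,dt_j)
\]
be the infinite tensor product with reference vector $\Omega=\otimes_jh$. Let $D_j$ be $D$ acting on the $j$th factor. The multiplication operators $t_j$ commute, and in the state $\Omega$ they are independent with density $|h|^2$. For a bounded operator $G$ on $\cH\otimes\cF$, we denote by $\langle G\rangle$ its compression to $\cH\otimes\Omega\cong\cH$. For finite $Q\subset\Z^d$ we put $h_Q(t)=\prod_{j\in Q}h(t_j)$.

A bounded operator on $\cF$ is {\it local of class $C^r$} if it acts on finitely many factors and its conjugate by $\exp(i\sum_js_jD_j)$ is a $C^r$ function of $s$ in norm. A {\it block generator} on $Q$ is an operator
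\begin{equation}\label{gen}
J=\sum_{j\in Q}c_jD_j+K,\qquad c_j\geq0,\qquad\sum_{j\in Q}c_j=1,\qquad Jh_Q=0,
\end{equation}
where $K$ is self-adjoint, acts on the factors in $Q$, and is local of class $C^{k+3}$. Let $J_x$ and $K_x$ be the translates by $x\in\Z^d$. For a local operator $Y$ of class $C^1$, the sum
\[
\cD Y=\sum_xi[J_x,Y]=\sum_ji[D_j,Y]+\sum_xi[K_x,Y]
\]
is finite. The map $\cD$ sends class $C^r$ into class $C^{r-1}$ for $1\leq r\leq k+3$. Given a bounded function $\zeta$ such that $\zeta(t_0)$ is of class $C^{k+3}$, we define
\begin{equation}\label{Xtheta}
X_l=\sum_ju_j\otimes\cD^l\zeta(t_j)\quad(0\leq l\leq k+3),\qquad
X(\theta)=\sum_{l=0}^{k+2}\frac{(-i\theta)^l}{l!}X_l .
\end{equation}
These operators are bounded, since $u_j\geq0$ and $\sum_ju_j\leq1$.

\begin{lemma}\label{deform}
Let $S(z)=S_0+S_1(z)$ act on $\cH$, where $S_0$ is self-adjoint and $S_1$ is a holomorphic family of bounded operators on an open set $\mathcal U$. Assume that the derivatives of $S_1$ of orders $1,\ldots,k$ are bounded by $C_0$. Suppose that, for $z\in\mathcal U$, the operator $X_0-S(z)$ has a bounded inverse and
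\begin{equation}\label{lower}
\|(X(\theta)-S(z))\phi\|\geq c\,\theta\|\phi\|,\qquad0<\theta\leq\theta_0,
\end{equation}
on its domain, with $c>0$. Then the derivatives of $\langle(X_0-S(z))^{-1}\rangle$ of order at most $k$ are bounded on $\mathcal U$. The bound depends only on $k,c,\theta_0,C_0$, and $\|X_{k+3}\|$.
\end{lemma}

\noindent{\bf Proof:}
The inverse $G=(X(\theta)-S(z))^{-1}$ exists for small $\theta$. By (\ref{lower}) and the continuity method, it exists for all $\theta\in[0,\theta_0]$, and $\|G\|\leq(c\theta)^{-1}$.

Since $S(z)$ acts only on $\cH$, the operator $G$ is norm differentiable under conjugation by the groups $e^{isD_j}$, and $[J_x,G]=-G[J_x,X(\theta)]G$. As $J_x$ is symmetric and $J_x\Omega=0$, we get $\langle G[J_x,X(\theta)]G\rangle=0$. Put $n=k+2$. The series
\[
\sum_xi[J_x,X(\theta)]=\sum_{l=0}^n\frac{(-i\theta)^l}{l!}X_{l+1}\equiv Y
\]
converges strongly, because its partial sums are uniformly bounded and are eventually constant on vectors of compact spatial support. Hence $\langle GYG\rangle=0$. Now $\partial_\theta X(\theta)=-iY+i(-i\theta)^nX_{n+1}/n!$, so that
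\[
\partial_\theta\langle G\rangle=-i\,\frac{(-i\theta)^n}{n!}\,\langle GX_{n+1}G\rangle .
\]
After at most $k$ differentiations in $z$, each term on the right contains at most $n$ factors $G$. It is therefore bounded uniformly in $\theta$ and $z$. The $z$-derivatives of $G$ at $\theta=\theta_0$ are also bounded, and integration over $[0,\theta_0]$ gives the result. $\Box$

\medskip
In the rest of this section, $D=-i\,d/dt$. By a theorem of Bony \cite{Bony}, a nonnegative $C^{2m}$ function on $\R$ is the sum of the squares of two real $C^m$ functions. We can therefore fix a complex-valued $h\in C^{k+4}(\R)$ with $|h|^2=\rho$.

Fix an odd integer $\ell\geq3$ with $\supp u\subset\Lambda_\ell$. For an integer $L\geq\ell$, let $Q=\Z^d\cap\Lambda_{5L}$ and $H_t=H_0+\sum_{j\in Q}t_ju_j$. Then $\supp u_j\subset\Lambda_{6L}$ for $j\in Q$, and $u_j=0$ on $\Lambda_{4L}$ for $j\notin Q$. Let $\cY$ be the space of $\phi\in H^2_{loc}(\Lambda_{6L})$ for which
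\[
\|\phi\|_\cY^2=\|\phi\|_{\Lambda_{6L}}^2+\|H_0\phi\|_{\Lambda_{6L}}^2<\infty .
\]
By interior elliptic estimates, $\cY$ is a Hilbert space, and $\phi\mapsto u_j^{1/2}\phi$ is compact from $\cY$ to $L^2$ for $j\in Q$. We keep the same notation for norms of vector-valued functions. The next theorem is proved in section \ref{spave}.

\begin{theorem}\label{local}
Let $E\in\R$ and $\epsilon>0$. There are $L$, $C$, and a block generator (\ref{gen}) on $Q$ with the following properties. The operator $K$ on $L^2(\R^Q)$ has finite rank and range in $L^2(\cO^Q)$, and for all $\phi\in\cY\otimes L^2(\cO^Q)$,
\begin{equation}\label{localineq}
\sum_{j\in Q}\langle\phi,u_j\otimes i[K,t_j]\,\phi\rangle\geq-\epsilon L^{-d}\|\phi\|_\cY^2-C\|(H_t-E)\phi\|^2_{\Lambda_{4L}} .
\end{equation}
\end{theorem}

\noindent{\bf Proof of Theorems \ref{average} and \ref{main}.}

\noindent
1. Choose a smooth real function $p$ such that $p(t)=t$ on $[a,b]$, $0\leq p'\leq1$, and $p'$ has compact support. Put $\zeta=p-i(1-p')$. Then
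\[
H_0+X_0=\mathbf H-i\beta,\qquad\mathbf H=H_0+\sum_ju_j\,p(t_j),\qquad\beta=\sum_ju_j\,(1-p'(t_j)).
\]
Here $\mathbf H$ is self-adjoint and $0\leq\beta\leq1$, so $H_0+X_0-z$ is invertible for $\Im z>0$. Since $\zeta(t)=t$ on the support of $\rho$,
\begin{equation}\label{dilation}
\langle(H_0+X_0-z)^{-1}\rangle=\E\{(H_\omega-z)^{-1}\}.
\end{equation}

\noindent
2. Fix $E\in\R$. The operator $\mathbf H-E$ is a direct integral of operators $H_0+W$ with $\|W\|_\infty\leq R_0\equiv|E|+\|p\|_\infty$. For $\phi$ in the domain of $\mathbf H$, Lemma \ref{ucp} therefore gives
\begin{equation}\label{ucglobal}
\|\phi\|^2\leq C_U\big(\langle\phi,\tV\phi\rangle+\|(\mathbf H-E)\phi\|^2\big).
\end{equation}
Choose $\epsilon$ so that $6^d\epsilon(1+2R_0^2)=(2C_U)^{-1}$, and take the block generator of Theorem \ref{local}.

Let $P$ be multiplication by the indicator of $\cO^Q$. Since $K=PKP$, we have $[K,\zeta(t_j)]=P[K,t_j]P$ for $j\in Q$. Moreover, $(H_t-E)P\phi=P(\mathbf H-E)\phi$ on $\Lambda_{4L}$. We apply (\ref{localineq}) to $P\phi$, after expanding in a basis for the factors outside $Q$. By magnetic translation, we obtain for every $x\in\Z^d$
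\[
\langle\phi,i[K_x,X_0]\phi\rangle\geq-\epsilon L^{-d}\big(\|\phi\|^2_{\Lambda_{6L}(x)}+\|H_0\phi\|^2_{\Lambda_{6L}(x)}\big)-C\|(\mathbf H-E)\phi\|^2_{\Lambda_{4L}(x)}.
\]
We sum over $x$. Each point lies in at most $(6L)^d$ of the cubes, and $\|H_0\phi\|^2\leq2\|(\mathbf H-E)\phi\|^2+2R_0^2\|\phi\|^2$. The remaining part of $X_1$ is $\sum_ju_j\zeta'(t_j)$, whose real part is $\tV-\beta$. With (\ref{ucglobal}), we arrive at
\begin{equation}\label{mourre}
\Re\langle\phi,X_1\phi\rangle\geq(2C_U)^{-1}\|\phi\|^2-\langle\phi,\beta\phi\rangle-C\|(\mathbf H-E)\phi\|^2 .
\end{equation}

\noindent
3. Let $\|\phi\|=1$, $\Im z>0$, $0<\theta\leq1$, and $g=(H_0+X(\theta)-z)\phi$. Then
\[
\|g\|\geq-\Im\langle\phi,g\rangle\geq\langle\phi,\beta\phi\rangle+\theta\,\Re\langle\phi,X_1\phi\rangle-C\theta^2 .
\]
Since $\beta^2\leq\beta$, we also have
\[
\|(\mathbf H-E)\phi\|^2\leq C\big(\|g\|^2+\langle\phi,\beta\phi\rangle+\theta^2+|z-E|^2\big).
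\]
Combining these two bounds with (\ref{mourre}), we find
\[
\|g\|+C\theta\|g\|^2\geq(1-C\theta)\langle\phi,\beta\phi\rangle+\theta\big((2C_U)^{-1}-C\theta-C|z-E|^2\big).
\]
Hence there are $c,\theta_0>0$ such that $\|g\|\geq c\theta$ whenever $\theta\leq\theta_0$ and $|z-E|<\theta_0$. This is (\ref{lower}) for $S(z)=z-H_0$. By Lemma \ref{deform}, the $k$th derivative of (\ref{dilation}) is bounded on a half-disk centered at $E$. Covering $I$ by finitely many such disks, we obtain Theorem \ref{average}.

\noindent
4. By Theorem \ref{average}, the averaged resolvent has boundary values on $\R$ that are $C^\infty$ in norm. Stone's formula gives a norm-smooth function $n$ such that $\E\{F(H_\omega)\}=\int F(E)n(E)\,dE$ for $F\in C_0^\infty(\R)$. Fix $g\in C_0^\infty(\R)$ and put $F_\tau(E)=e^{i\tau E}g(E)$. Integration by parts shows that $\|\E\{F_\tau(H_\omega)\}\|$ decays faster than any power of $|\tau|$. We apply Lemma \ref{trace} with $\lambda=|\tau|^m$ and get
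\[
\Big|\int e^{i\tau E}g(E)\,dN(E)\Big|\leq C_m|\tau|^{-m},\qquad|\tau|\geq1,
\]
for every $m$. Thus the measure $g\,dN$ has a smooth density for every $g$, and Theorem \ref{main} follows. $\Box$

\section{Spectral Averaging on Large Blocks}\label{spave}

It is easy to find some $K$ that satisfies (\ref{gen}). With $g=-\sum_jc_jD_jh_Q$, the number $\langle h_Q,g\rangle$ is real, and
\begin{equation}\label{K0}
K^0=|g\rangle\langle h_Q|+|h_Q\rangle\langle g|-\langle h_Q,g\rangle\,|h_Q\rangle\langle h_Q|
\end{equation}
is self-adjoint and sends $h_Q$ to $g$. We may add to $K^0$ any self-adjoint operator that annihilates $h_Q$. We shall choose this operator by duality, and so we first study the functions on which it has no effect.

Until the proof of Theorem \ref{local}, the finite set $Q$ is arbitrary. Besides the function $h$ of section \ref{mainproof}, we allow $h$ to be a positive Gaussian, in which case $\cO=\R$. The symbol $\E$ denotes integration over $\cO^Q$ against $|h_Q|^2dt$. All Hilbert spaces are separable.

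Let $\mathfrak K$ be the real vector space of self-adjoint, finite-rank operators on $L^2(\R^Q)$ with range in
\[
\Big\{\alpha/\overline{h_Q}\ :\ \alpha\in C_0^\infty(\cO^Q),\ \textstyle\int\alpha=0\Big\}.
\]
They annihilate $h_Q$. For a family $F=(F_j)_{j\in Q}$ of square-integrable functions on $\cO^Q$ with values in a Hilbert space, put
\[
q_K(F)=\sum_{j\in Q}\langle F_j,i[K,t_j]F_j\rangle .
\]
We call $\Phi=(\Phi_j)_{j\in Q}$ a {\it null family} if $\E\|\Phi\|^2\leq1$ and $q_K(h_Q\Phi)=0$ for all $K\in\mathfrak K$. Here $\|\Phi\|^2=\sum_j\|\Phi_j\|^2$. Finally, we set $\one=(1,\ldots,1)$ and $\delta(t)=\min_j\dist(t_j,\R\setminus\cO)$.

\begin{proposition}\label{null}
Let $\Phi$ be a null family.
\begin{enumerate}
\item If $\cO=\R$, then $\Phi$ is almost everywhere constant.
\item Assume (H3) and let $\sigma>0$. For almost every $t\in\cO^Q$,
\begin{align}
\|\Phi(t)\|&\leq20(b-a)\,\delta(t)^{-1},\label{harnack}\\
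\|\Phi(t+\sigma\one)-\Phi(t)\|&\leq40(b-a)\,\sigma\,\delta(t)^{-2}\quad\mbox{if }\delta(t)\geq2\sigma .\label{lipschitz}
\end{align}
Moreover, for $D=-i\,d/dt$,
\begin{equation}\label{cost}
q_{K^0}(h_Q\Phi)=-\sum_jc_j\,\E\|\Phi_j\|^2 .
\end{equation}
\end{enumerate}
\end{proposition}

It is essential that the constants do not depend on $Q$. The proof rests on a one-parameter statement. As in \cite{CHK}, a dilation reduces it to a scalar computation.

\begin{lemma}\label{loewner}
Let $I$ be an open interval, let $\Psi\in L^2_{loc}(I)$ take values in a Hilbert space, and let $f$ be a real function. Suppose that
\begin{equation}\label{kernel}
(s-s')\langle\Psi(s'),\Psi(s)\rangle=f(s)-f(s')
\end{equation}
for all $s,s'$ in a subset of $I$ of full measure. Then, on a possibly smaller set of full measure,
\begin{equation}\label{schwarz}
\|\Psi(s)-\Psi(s')\|\leq\frac{|s-s'|}{\dist(s,\R\setminus I)}\,\|\Psi(s')\| ,
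\end{equation}
where the right side is zero if $I=\R$. Also, $f$ agrees almost everywhere with a $C^1$ function whose derivative is $\|\Psi\|^2$.
\end{lemma}

\noindent{\bf Proof:}
Consider finite sums $v=\sum_n\alpha_n\Psi(s_n)$ and $w=\sum_n\alpha_ns_n\Psi(s_n)$ with $\sum_n\alpha_n=0$. By (\ref{kernel}), $\langle v,w\rangle$ is real. Hence $w+iv\mapsto w-iv$ is a well-defined linear isometry. It extends to a unitary operator $U$ on a larger Hilbert space. By construction,
\[
\xi=\big((s-i)-(s+i)U\big)\Psi(s)
\]
does not depend on $s$.

Represent $U$ as multiplication by a unimodular function $\lambda$ on an $L^2$-space, and put $x=i(1+\lambda)/(1-\lambda)\in\R\cup\{\infty\}$. The function $(s-i)-(s+i)\lambda$ equals $(1-\lambda)(s-x)$ where $\lambda\neq1$, and $-2i$ where $\lambda=1$. For all but countably many $s$, it is nonzero almost everywhere, and $\Psi(s)$ is $\xi$ divided by this function. Now $(s-x)^{-2}$ is not integrable near $s=x$, whereas $\Psi\in L^2_{loc}(I)$. By Tonelli's theorem, $\xi$ vanishes almost everywhere on $\{x\in I\}$. The identity
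\[
\Psi(s)-\Psi(s')=\frac{s-s'}{x-s}\,\Psi(s')
\]
then gives (\ref{schwarz}). In particular, $\Psi$ has a continuous version, and the last assertion follows from (\ref{kernel}). $\Box$

\medskip
\noindent{\bf Proof of Proposition \ref{null}.}

\noindent
1. The family $\Phi$ is locally square integrable on $\cO^Q$. Define
\[
\kappa(t,t')=\sum_j(t_j-t_j')\langle\Phi_j(t'),\Phi_j(t)\rangle .
\]
The complex span of $\mathfrak K$ contains the rank-one operators $|\alpha'/\overline{h_Q}\rangle\langle\alpha/\overline{h_Q}|$. Hence
\[
\iint\overline{\alpha(t)}\,\alpha'(t')\,\kappa(t,t')\,dt\,dt'=0
\]
whenever $\alpha,\alpha'\in C_0^\infty(\cO^Q)$ have integral zero. Let $t,t',t^0$ be Lebesgue points of $\Phi$. We take for $\alpha$ and $\alpha'$ differences of approximate identities, centered at $t,t^0$ and at $t',t^0$ respectively. In the limit, $\kappa(t,t')=f(t)-\overline{f(t')}$, where $f(t)=\kappa(t,t^0)$. The choice $t=t'$ shows that $f$ is real. Thus, for all Lebesgue points $t$ and $t'$,
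\begin{equation}\label{model}
\sum_j(t_j-t_j')\langle\Phi_j(t'),\Phi_j(t)\rangle=f(t)-f(t').
\end{equation}
Let $v\in[0,\infty)^Q$ be nonzero. By Fubini's theorem, Lemma \ref{loewner} applies on almost every line parallel to $v$, with
\[
\Psi(s)=\big(v_j^{1/2}\Phi_j(t+sv)\big)_{j\in Q},\qquad I=\{s:t+sv\in\cO^Q\}.
\]
If $\cO=\R$, it follows that $\Phi$ is invariant under translation by every vector with positive entries. This proves the first assertion.

\noindent
2. Assume (H3) and take $v=\one$, so that $\dist(0,\R\setminus I)=\delta(t)$. For almost every $t$, by (\ref{schwarz}), we can choose $s\in(\delta(t)/4,\delta(t)/3)$ such that $t+s\one$ is a Lebesgue point and $\|\Phi(t+s\one)-\Phi(t)\|\leq\frac12\|\Phi(t)\|$. Then
\[
f(t+s\one)-f(t)=s\langle\Phi(t),\Phi(t+s\one)\rangle\geq\tfrac18\delta(t)\|\Phi(t)\|^2 .
\]
We may choose $t^0$ with $\|\Phi(t^0)\|\leq1$. Then $|f|\leq(b-a)\|\Phi\|$, and the left side is at most $\frac52(b-a)\|\Phi(t)\|$. This proves (\ref{harnack}). Estimate (\ref{lipschitz}) follows from (\ref{harnack}) and (\ref{schwarz}).

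\noindent
3. We have $fh_Q\in L^2$ and $K^0h_Q=i\sum_jc_j\partial_jh_Q$. Integrating (\ref{model}) against $i\,\overline{h_Q(t')}K^0(t',t)h_Q(t)$, we obtain
\[
q_{K^0}(h_Q\Phi)=i\langle K^0h_Q,fh_Q\rangle-i\langle fh_Q,K^0h_Q\rangle=\sum_jc_j\int f\,\partial_j|h_Q|^2\,dt .
\]
On almost every line parallel to the $j$th axis, Lemma \ref{loewner} gives $\partial_jf=\|\Phi_j\|^2$. We integrate by parts along these lines. There are no boundary terms, since $|f|\leq C/\delta$ and $\rho$ vanishes to infinite order at $a$ and $b$. This gives (\ref{cost}). $\Box$

\medskip
The duality step is contained in the next lemma. A Hermitian form is called compact if it is the form of a compact operator.

\begin{lemma}\label{separation}
Let $q^0$ be a compact Hermitian form on a Hilbert space $\mathcal X$, and let $\mathfrak Q$ be a real vector space of such forms. Let $R$ be a bounded operator from $\mathcal X$ to a Hilbert space, and let $\epsilon>0$. Suppose that $\sum_nq^0(\phi^n)\geq-\epsilon$ for every sequence $(\phi^n)$ such that
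\begin{equation}\label{dual}
\sum_n\|\phi^n\|^2\leq1,\qquad R\phi^n=0,\qquad\sum_nq(\phi^n)=0\quad\mbox{for all }q\in\mathfrak Q .
\end{equation}
Then there are $q\in\mathfrak Q$ and $C\geq0$ such that $q^0(\phi)+q(\phi)\geq-2\epsilon\|\phi\|^2-C\|R\phi\|^2$ on $\mathcal X$.
\end{lemma}

\noindent{\bf Proof:}
We identify forms with operators. If the conclusion fails, the convex set of operators $q^0+q+CR^*R+2\epsilon$, with $q\in\mathfrak Q$ and $C\geq0$, does not meet the open cone of positive invertible operators. By the Hahn--Banach theorem, there is a positive functional $\varphi$ on the bounded self-adjoint operators, with $\varphi(1)=1$, that is nonpositive on this set. Consequently $\varphi(q)=0$ for $q\in\mathfrak Q$, $\varphi(R^*R)=0$, and $\varphi(q^0)\leq-2\epsilon$.

On compact operators, $\varphi$ is given by a nonnegative trace class operator $\sum_n|\phi^n\rangle\langle\phi^n|$ of trace at most one. For every finite-rank orthogonal projection $P$,
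\[
\sum_n\|PR\phi^n\|^2=\varphi(R^*PR)\leq\varphi(R^*R)=0 .
\]
Thus (\ref{dual}) holds while $\sum_nq^0(\phi^n)\leq-2\epsilon$, a contradiction. $\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{local}.} In steps 1--3, the constants $C$ do not depend on $L$ or on the sequence $(\phi^n)$.

\noindent
1. Fix $\eta_1\in C_0^\infty(\Lambda_2)$ with $0\leq\eta_1\leq1$ and $\eta_1=1$ on $\Lambda_1$. Put $\eta(x)=\eta_1(x/L)$ and $c_j=\eta(j)/Z$, where $Z=\sum_j\eta(j)\geq L^d$. We shall apply Lemma \ref{separation} with
\[
\mathcal X=\cY\otimes L^2(\cO^Q),\qquad R\phi=\chi_{\Lambda_{4L}}(H_t-E)\phi .
\]
The form $q^0$ is the left side of (\ref{localineq}) for $K=K^0$, and $\mathfrak Q$ consists of the same expressions for $K\in\mathfrak K$. These forms are compact, because $u_j^{1/2}:\cY\to L^2$ is compact and $[K,t_j]$ has finite rank.

Let $(\phi^n)$ satisfy (\ref{dual}). For $t\in\cO^Q$, put
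\[
\phi(t)=\big(\phi^n(t)/h_Q(t)\big)_n\in\cY\otimes\ell^2,\qquad\Phi_j(t)=u_j^{1/2}\phi(t).
\]
Then $\E\|\phi\|_\cY^2\leq1$, the family $\Phi$ is null, and $(H_t-E)\phi(t)=0$ on $\Lambda_{4L}$ for almost every $t$. By (\ref{cost}),
\begin{equation}\label{mass}
\sum_nq^0(\phi^n)=-Z^{-1}\E\{m\},\qquad m(t)\equiv\sum_j\eta(j)\|\Phi_j(t)\|^2 .
\end{equation}
We must show that $\E\{m\}$ is small when $L$ is large.

\noindent
2. Let $\sigma=L^{-d-1}$, and let $\mathcal G$ be the set of $t$ for which
\[
\delta(t)\geq2\sigma,\qquad\|\phi(t)\|_\cY\leq L,\qquad\|\phi(t+\sigma\one)\|_\cY\leq L .
\]
The laws of $t$ and $t+\sigma\one$ differ by at most $|Q|\sigma\|\rho'\|_1$ in total variation. By Chebyshev's inequality, the complement of $\mathcal G$ has probability at most $C|Q|\sigma+2L^{-2}\leq C/L$.

For $t\in\mathcal G$, write $\phi=\phi(t)$, $\delta=\delta(t)$, and $\psi=\sigma^{-1}(\phi(t+\sigma\one)-\phi(t))$. Outside a set of measure zero,
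\begin{equation}\label{jordan}
(H_{t+\sigma\one}-E)\psi=-\tV\phi\quad\mbox{on }\Lambda_{4L},
\end{equation}
and Proposition \ref{null} gives
\[
\|\tV^{1/2}\phi\|_{\Lambda_{4L}}\leq C\delta^{-1},\qquad\|\tV^{1/2}\psi\|_{\Lambda_{4L}}\leq C\delta^{-2}.
\]
In addition, $\|\phi\|_{\Lambda_{4L}}\leq L$, $\|\psi\|_{\Lambda_{4L}}\leq2L^{d+2}$, and $\delta\leq b-a$. The unique continuation estimate (\ref{uclocal}) therefore yields
\begin{equation}\label{interior}
\|\phi\|_{\Lambda_{2L}}\leq C\delta^{-1},\qquad\|\psi\|_{\Lambda_{2L}}\leq C\delta^{-2}.
\end{equation}
We pair (\ref{jordan}) with $\eta\phi$ and use the equation for $\phi$. This gives
\[
\langle\eta\phi,\tV\phi\rangle=-\big\langle[H_0,\eta]\phi+\sigma\tV\eta\phi,\ \psi\big\rangle .
\]
We have $[H_0,\eta]=-2\nabla\eta\cdot(\nabla-iA_0)-\Delta\eta$. Caccioppoli's inequality, whose constant does not depend on $A_0$, gives $\|[H_0,\eta]\phi\|\leq CL^{-1}\|\phi\|_{\Lambda_{2L}}$. Also, $|\eta(j)-\eta(x)|\leq C/L$ for $x\in\supp u_j$. With (\ref{interior}), we conclude that
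\[
m(t)\leq\langle\eta\phi,\tV\phi\rangle+CL^{-1}\|\Phi(t)\|^2\leq CL^{-1}\delta(t)^{-3}\quad\mbox{on }\mathcal G .
\]

\noindent
3. Off $\mathcal G$ we use $m\leq C\delta^{-2}$, which follows from (\ref{harnack}). Since $\rho$ vanishes to infinite order at $a$ and $b$, we have $\E\{\delta^{-8d}\}\leq C|Q|$. Jensen's inequality gives $\E\{\delta^{-4}\}\leq CL^{1/2}$. Therefore
\[
\E\{m\}\leq CL^{-1}\E\{\delta^{-3}\}+CL^{-1/2}\big(\E\{\delta^{-4}\}\big)^{1/2}\leq CL^{-1/4}.
\]

\noindent
4. For large $L$, the sum in (\ref{mass}) is thus at least $-\frac12\epsilon L^{-d}$. Lemma \ref{separation} provides $K^1\in\mathfrak K$ such that (\ref{localineq}) holds for $K=K^0+K^1$. The range of $K$ consists of $C^{k+3}$ functions supported in $[a,b]^Q$, so $K$ is local of class $C^{k+3}$. Since $K^1h_Q=0$, we have a block generator. $\Box$

\section{The Density of States for Random Toeplitz Matrices}\label{sectoep}

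The operator associated with $\gamma_T$ is nonlocal, and its random variables are unbounded. We deal with the second difficulty by a Cayley transform. The first is overcome because null families are now constant.

From \cite{BDJ} we use only the moments of $\gamma_T$. The odd moments vanish. The moment of order $2n$ is the sum, over the pairings of $\{1,\ldots,2n\}$, of the volumes
\begin{equation}\label{moments}
\mbox{vol}\,\{(x,q):\ x+q_1+\cdots+q_l\in[0,1]\ \mbox{ for }0\leq l\leq2n\}.
\end{equation}
Here $q_i=-q_j$ if $i$ and $j$ are paired, and the volume is taken in $x$ and in one variable from each pair. Each volume is at most one, so $\gamma_T$ is determined by its moments.

Fix $E\in\R$ and $k\geq0$. We use the dilation of section \ref{mainproof} with $\cH=\ell^2(\Z)$ and with $h>0$, where $h^2$ is the Gaussian density of mean $-E$ and variance $2$. Let $V=\sum_ju_j\otimes t_j$, a self-adjoint operator on $\cH\otimes\cF$. Let $\Pi$ be the projection on $\ell^2(\Z)$ whose Fourier multiplier is the indicator of $[0,\frac12]\subset\R/\Z$. Put $e=\Pi\delta_0\otimes\Omega$, where $\delta_0$ is the unit vector at the origin.

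\medskip
\noindent{\bf Proof of Theorem \ref{toeplitz}.}

\noindent
1. The operator $V$ maps $\cH$-valued polynomials of degree at most $n$ in the $t_j$ boundedly to those of degree at most $n+1$. Hence the vectors $(\Pi V)^ne$ are defined, and $T=\Pi V$ is symmetric on their span $\mathcal E$.

We compute $\langle e,(T+E)^{2n}e\rangle$ by Wick's formula in the Fourier representation. Each pair contributes a factor $2$ and an integral over opposite momentum transfers $\pm q$, with $|q|<\frac12$. Each $\Pi$ confines the momentum to $[0,\frac12]$, and no such transfer can connect this interval to another of its integer translates. A pairing thus contributes $2^n2^{-n-1}$ times the volume (\ref{moments}). The odd moments vanish. So $T+E$ has the moments of $\gamma_T$ in the unit vector $\sqrt2\,e$. As the moment problem is determinate, $T$ is essentially self-adjoint in the closure of $\mathcal E$, and
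\begin{equation}\label{stieltjes}
2\langle e,(T-w)^{-1}e\rangle=\int\frac{d\gamma_T(x)}{x-E-w},\qquad\Im w>0 .
\end{equation}

\noindent
2. Take $\zeta(t)=(t-i)/(t+i)$ in (\ref{Xtheta}), so that $X_0=(V-i)(V+i)^{-1}$ is unitary. For $0<r<1$ and $\Im w>0$, put
\[
S(w)=\lambda\Pi+r\Pi^\perp,\qquad\lambda=\frac{w-i}{w+i}.
\]
Then $\|S(w)\|<1$, so $X_0-S(w)$ is invertible. If $\xi=(V+i)\phi$ and $\mu=(1+r)/(1-r)$, then
\begin{equation}\label{cayley}
(X_0-S(w))\xi=(1-\lambda)\Pi(V-w)\phi+(1-r)\Pi^\perp(V-i\mu)\phi .
\end{equation}
Apply this to $\xi=(X_0-S(w))^{-1}e$, and put $v_r=(1-\lambda)\phi$. We get $(V-w\Pi-i\mu\Pi^\perp)v_r=e$. Taking imaginary parts,
\[
\Im w\,\|\Pi v_r\|^2+\mu\|\Pi^\perp v_r\|^2\leq\|\Pi v_r\| .
\]
So $v_r$ stays bounded and $\Pi^\perp v_r\to0$ as $r\to1$. For $g\in\mathcal E$,
\[
\langle(T-\bar w)g,v_r\rangle=\langle g,e\rangle-\langle Vg,\Pi^\perp v_r\rangle\longrightarrow\langle g,e\rangle .
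\]
Since $(T-\bar w)\mathcal E$ is dense in the closure of $\mathcal E$, it follows that $\langle e,v_r\rangle\to\langle e,(T-w)^{-1}e\rangle$. On the other hand, $X_0\xi=\xi-2i\phi$ gives $2i\Pi\phi=(1-\lambda)\Pi\xi-e$. Thus
\begin{equation}\label{limit}
\langle e,(T-w)^{-1}e\rangle=\lim_{r\to1}\frac{1-\lambda}{2i}\Big((1-\lambda)\langle e,(X_0-S(w))^{-1}e\rangle-\frac12\Big).
\end{equation}

\noindent
3. We construct a block generator. Let $D$ be the operator $-i\partial_\vartheta$ on the circle, carried unitarily to $L^2(\R)$ by the substitution $\zeta(t)=e^{i\vartheta}$. On Schwartz functions, $D=-\frac i2((1+t^2)\partial_t+t)$. It preserves the Schwartz space, and
\[
i[D,\zeta]=i\zeta,\qquad i[D,t]=\tfrac12(1+t^2).
\]
Put $\nu=\frac12\E\{1+t_0^2\}$. Choose a summable sequence $\psi$ in the range of $\Pi$ with $\psi_0=1$, for instance one whose Fourier transform is a smooth bump in $(0,\frac12)$. Choose a finite set $Q\ni0$ so large that $\tau=\sum_{j\notin Q}|\psi_j|$ satisfies $\nu\tau^2\leq\frac18$. Let $c_0=1$, let $c_j=0$ otherwise, and define $K^0$ by (\ref{K0}). On $\mathcal X=\ell^2(Q)\otimes L^2(\R^Q)$, consider the bounded functional
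\[
\Gamma(\phi)=\sum_{j\in Q}\overline{\psi_j}\,\langle t_jg_0,\phi_j\rangle,\qquad g_0=\tfrac12(t_0+E)h_Q .
\]
Note that $\|g_0\|^2=\frac12$, and that $\langle t_jg_0,h_Q\rangle$ equals $1$ for $j=0$ and $0$ otherwise.

By Proposition \ref{null}, a null family $\Phi$ is constant. Hence $\Gamma(h_Q\Phi)=\Phi_0$. Since $K^0h_Q=-D_0h_Q$, we also have
\[
q_{K^0}(h_Q\Phi)=-\sum_j\|\Phi_j\|^2\langle h_Q,i[D_0,t_j]h_Q\rangle=-\nu\|\Phi_0\|^2 .
\]
The finite-rank form $q^0=q_{K^0}+\nu|\Gamma|^2$ therefore satisfies the hypothesis of Lemma \ref{separation}, with $\mathfrak Q=\{q_K:K\in\mathfrak K\}$, $R=0$, and any $\epsilon>0$. We obtain $K\in K^0+\mathfrak K$ with
\begin{equation}\label{toeplocal}
q_K(\phi)\geq-\nu|\Gamma(\phi)|^2-(8|Q|)^{-1}\|\phi\|^2,\qquad\phi\in\mathcal X .
\end{equation}
The range of $K$ consists of Schwartz functions, so $J=D_0+K$ is a block generator.

\noindent
4. For this generator, $X_1=iX_0(1+M)$, where $M=\sum_x(X_0^*K_xX_0-K_x)$ is bounded and self-adjoint. Let $\xi\in\cH\otimes\cF$ and $\phi=(V+i)^{-1}\xi$. Since $(t_j+i)K_x(t_j-i)-(t_j-i)K_x(t_j+i)=2i[K_x,t_j]$,
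\[
\langle\xi,M\xi\rangle=2\sum_x\sum_{j\in Q+x}\langle\phi_j,i[K_x,t_j]\phi_j\rangle .
\]
We apply the translates of (\ref{toeplocal}). The translate $\Gamma_x(\phi)$ is now a vector in the factors outside $Q+x$, and
\[
\|\Gamma_x(\phi)\|^2\leq\frac12\Big\|\sum_{j\in Q}\overline{\psi_j}\,(V\phi)_{x+j}\Big\|^2 .
\]
If the sum is extended to all $j\in\Z$, then $V\phi$ can be replaced by $\Pi V\phi$, because the translates of $\psi$ lie in the range of $\Pi$. Young's inequality gives
\[
\sum_x\|\Gamma_x(\phi)\|^2\leq\|\psi\|_1^2\,\|\Pi V\phi\|^2+\tau^2\|V\phi\|^2 .
\]
Both $\|\phi\|$ and $\|V\phi\|$ are at most $\|\xi\|$. We thus obtain the counterpart of (\ref{mourre}),
\begin{equation}\label{toepmourre}
\langle\xi,(1+M)\xi\rangle\geq\tfrac12\|\xi\|^2-C\|\Pi V\phi\|^2 .
\end{equation}

\noindent
5. Let $\|\xi\|=1$, $|w|\leq1$, $0<\theta\leq1$, and $g=(X(\theta)-S(w))\xi$. As $|1-\lambda|\geq1$, formula (\ref{cayley}) gives $\|\Pi V\phi\|\leq\|g\|+C\theta+|w|$. Also, $X(\theta)=X_0(1+\theta(1+M))+O(\theta^2)$. By (\ref{toepmourre}),
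\[
1+\|g\|\geq\Re\langle X_0\xi,X(\theta)\xi\rangle\geq1+\tfrac12\theta-C\theta\big(\|g\|+\theta+|w|\big)^2-C\theta^2 .
\]
Hence $\|g\|\geq c\theta$ for $\theta,|w|\leq\theta_0$, with $c,\theta_0>0$ independent of $r$. By Lemma \ref{deform}, the expression under the limit in (\ref{limit}) has bounded derivatives up to order $k$ on the half-disk $\{|w|<\theta_0,\ \Im w>0\}$, uniformly in $r$. The same is then true of (\ref{stieltjes}). Since $E$ and $k$ were arbitrary, the Stieltjes transform of $\gamma_T$ extends smoothly to $\R$. The inversion formula shows that $\gamma_T$ has a $C^\infty$ density. $\Box$

\section{Appendix: Unique Continuation and Trace Estimates}\label{appendix}

We assume (H1)--(H3). Without a magnetic field, scale-free unique continuation estimates with explicit constants are proved in \cite{RV,Klein}. We do not need explicit constants, and a compactness argument suffices.

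\begin{lemma}\label{ucp}
For each $R_0$ there is a constant $C_U$ such that, for every real $W$ with $\|W\|_\infty\leq R_0$, every integer $L\geq\ell$, and every $\phi\in H^2_{loc}(\Lambda_{4L})$,
\begin{equation}\label{uclocal}
\|\phi\|^2_{\Lambda_{2L}}\leq C_U\Big(\|\tV^{1/2}\phi\|^2_{\Lambda_{4L}}+\|(H_0+W)\phi\|^2_{\Lambda_{4L}}+e^{-L}\|\phi\|^2_{\Lambda_{4L}}\Big).
\end{equation}
On the domain of $H_0$, we have $\|\phi\|^2\leq C_U(\langle\phi,\tV\phi\rangle+\|(H_0+W)\phi\|^2)$. Both bounds hold for functions with values in a Hilbert space.
\end{lemma}

\noindent{\bf Proof.}

\noindent
1. {\it One Cube.} Put $\epsilon=\frac12\ell^{-d}e^{-\ell}$. We claim that
\begin{equation}\label{cell}
\|\phi\|^2_{\Lambda_1(j)}\leq C\|u_j^{1/2}\phi\|^2+C\|(H_0+W)\phi\|^2_{\Lambda_\ell(j)}+\epsilon\|\phi\|^2_{\Lambda_\ell(j)} .
\end{equation}
By magnetic translation we may take $j=0$. If no $C$ works, there are $W_n$ and $\phi_n$ with $\|\phi_n\|_{\Lambda_\ell}=1$ and $\|\phi_n\|_{\Lambda_1}^2\geq\epsilon$, such that $u^{1/2}\phi_n$ and $(H_0+W_n)\phi_n$ tend to zero in $L^2(\Lambda_\ell)$. Along a subsequence, $W_n\to W$ weak-$*$ in $L^\infty$, and $\phi_n\to\phi$ weakly in $H^2_{loc}$ and strongly in $L^2_{loc}$. The limit $\phi$ is nonzero, solves $(H_0+W)\phi=0$ in $\Lambda_\ell$, and vanishes on an open set. This is impossible: an $H^2_{loc}$ function with $|\Delta\phi|\leq C(|\phi|+|\nabla\phi|)$ on a connected open set is zero if it vanishes on a nonempty open subset \cite[Section 17.2]{Ho}.

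\noindent
2. {\it Summation.} We may assume that the right side of (\ref{uclocal}) is finite. Multiply (\ref{cell}) by $w_j=\min(1,e^{L-|j|_\infty})$ and sum over $|j|_\infty\leq2L-\ell$. By the choice of $\epsilon$, the last terms add up to at most $\frac12\sum_iw_i\|\phi\|^2_{\Lambda_1(i)}$, where the sum is over unit cubes in $\Lambda_{4L}$. Those with $|i|_\infty\leq2L-\ell$ are absorbed on the left, and the others have $w_i\leq e^{\ell-L}$. This proves (\ref{uclocal}). The second bound follows as $L\to\infty$. For vector-valued functions, we sum over components. $\Box$

\medskip
The last lemma reduces a trace to finitely many matrix elements between nonrandom vectors.

\begin{lemma}\label{trace}
Let $I$ be a compact interval. There is a constant $C$ such that, for every bounded Borel function $F$ supported in $I$ and every $\lambda\geq1$,
\[
\Big|\int F\,dN\Big|\leq C\lambda^{d/2}\,\|\E\{F(H_\omega)\}\|+C\lambda^{-1}\|F\|_\infty .
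\]
\end{lemma}

\noindent{\bf Proof:}
Let $P_\lambda$ be the spectral projection onto $[0,\lambda]$ of the Neumann Laplacian on $\Lambda_1$. Its rank is at most $C\lambda^{d/2}$. By the interior elliptic estimate,
\[
\|(1-P_\lambda)\chi_{\Lambda_1}\phi\|^2\leq\lambda^{-1}\|\nabla\phi\|^2_{\Lambda_1}\leq C\lambda^{-1}\big(\|H_\omega\phi\|^2_{\Lambda_3}+\|\phi\|^2_{\Lambda_3}\big).
\]
We sum over an orthonormal basis of the range of $\chi_I(H_\omega)$. In terms of Hilbert--Schmidt norms, this gives
\[
\|(1-P_\lambda)\chi_{\Lambda_1}\chi_I(H_\omega)\|_2^2\leq C\lambda^{-1}\|\chi_{\Lambda_3}e^{-H_\omega}\|_2^2\leq C\lambda^{-1}.
\]
The last bound is uniform in $\omega$, by the diamagnetic inequality. Now split the trace in $\int F\,dN=\E\{\Tr\chi_{\Lambda_1}F(H_\omega)\chi_{\Lambda_1}\}$ between the range of $P_\lambda$ and its orthogonal complement. Since $P_\lambda$ is nonrandom, the first part is at most its rank times $\|\E\{F(H_\omega)\}\|$. The second is at most $C\lambda^{-1}\|F\|_\infty$. $\Box$

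\end{document}
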